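\documentclass{article}

\usepackage{amsmath,amssymb}

\newenvironment{proof}{\trivlist
\item[\hskip\labelsep{\it Proof}\,:]}{\hfill{$q.e.d$}\endtrivlist}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Stationary rotating surfaces bounded by a circle\\ and the spherical cap conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study compact embedded surfaces of Euclidean space whose mean curvature satisfies $2H=ar^2+b$, where $r$ is the distance to a fixed axis, and whose boundary is a circle of revolution about that axis. We prove that all such surfaces are axisymmetric if and only if $27a+2b^3=0$. For all other values of $a$ and $b$ we construct non-axisymmetric examples, and we find the largest cylinder about the axis that contains none. The case of constant mean curvature is included: a round circle bounds embedded surfaces of constant mean curvature of every positive genus. Thus the spherical cap conjecture for embedded surfaces is false.
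\end{abstract}

\section{Introduction}

Consider a weightless liquid that turns rigidly about the $x_3$-axis. In equilibrium, surface tension balances the pressure, which is an affine function of $r^2=x_1^2+x_2^2$. The mean curvature of the interface therefore satisfies
\begin{equation}\label{laplace}
2H=ar^2+b,\qquad a,b\in\R .
\end{equation}
Following L\'opez \cite{lo}, a compact solution of (\ref{laplace}) is called a stationary rotating surface, and an embedded one is called a rotating liquid drop. For $a=0$ we have the surfaces of constant mean curvature, or cmc-surfaces.

A closed drop has a horizontal plane of symmetry \cite{we}. With the inward orientation, it is a sphere if $a=0$ \cite{al} and it is axisymmetric if $a<0$ \cite{lo}, whereas for $a>0$ it need not be axisymmetric \cite{ka1}. Suppose now that the drop is attached to a horizontal circle centred on the axis. L\'opez \cite[Section 5]{lo} proved that it is axisymmetric provided that it lies on one side of the plane of the circle and that $a<0$ for the inward orientation. He asked whether every drop bounded by such a circle is a surface of revolution, and whether its mass center lies on the axis.

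For $a=0$ the first question is the embedded case of the spherical cap conjecture, stated in \cite{bemr}: a compact embedded cmc-surface bounded by a circle should be a planar disc or a spherical cap. This is true if the surface does not meet the exterior of the circle in its plane (Koiso \cite{ko}), if it is transverse to that plane along the boundary (Brito, Sa Earp, Meeks and Rosenberg \cite{bemr}), or if it lies in a solid cylinder of radius $1/|H|$ (Barbosa \cite{ba}). Kapouleas \cite{ka2} found other cmc-surfaces bounded by a circle, of genus at least three, but they have self-intersections. Recently Espinar \cite{es} and Maximo and Nunes \cite{mn} proved that every immersed cmc disc bounded by a circle is planar or a spherical cap. The embedded case is recorded as open in \cite{es,bu}.

In this paper we answer the question for all values of the constants.
\begin{quote}
\emph{All rotating liquid drops bounded by a horizontal circle centred on the axis are axisymmetric if and only if $27a+2b^3=0$.}
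\end{quote}
The positive statement (Theorem \ref{t-critical}) requires nothing about the genus or the position of the drop. If $27a+2b^3\neq0$, we choose the orientation so that this number is positive, and the symmetry is lost in two different ways.
\begin{enumerate}
\item If $a>0$, there are non-axisymmetric embedded discs. For $b\geq0$ they lie on one side of the plane of the circle and their mass center is off the axis (Theorem \ref{t-disc}).
\item If $a\leq0$, there are embedded examples of every positive genus (Theorem \ref{t-genus}). For $a=0$ they disprove the embedded spherical cap conjecture, and by \cite{es,mn} genus zero cannot occur.
\end{enumerate}
In both cases the radius of the circle is produced by the construction. We do not determine all the radii that can occur for given $a$ and $b$.

The second construction is the main part of the paper. For $a=0$ the idea is as follows. Take a sphere together with a second copy of one of its small caps. Divide the boundary circle into $2k$ arcs, and attach the large cap alternately to the two copies of the small one. The result is a branched cmc-surface of genus $k-1$ whose boundary runs once around the circle. For a suitable size of the cap it has a Jacobi field that pulls the two copies apart. We integrate this field, and each branch point opens into a small copy of half of Enneper's surface, which is embedded. That surface was studied by White \cite{wh}. The use of harmonic-type systems and quadratic differentials to perturb branched surfaces is familiar from the work of B\"ohme and Tromba \cite{bt}.

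Section \ref{s-preli} fixes the notation and describes the axisymmetric solutions. Section \ref{s-symmetry} contains the symmetry results, and Section \ref{s-disc} the examples with $a>0$. In Section \ref{s-jacobi} we study the branched surface, and in Section \ref{s-genus} we deform it into embedded drops.

\section{Preliminaries}\label{s-preli}

We use cylindrical coordinates $(r,\theta,x_3)$ with orthonormal frame $\{e_r,e_\theta,E_3\}$, and we write $F=ar^2+b$. Surfaces are connected, oriented and smooth up to the boundary. If $N$ is the Gauss map, the sign of $H$ is fixed by $\Delta x=2HN$. It is convenient to work with $n=-N=(n_1,n_2,n_3)$, which is the outer normal on a sphere with $H>0$.

\begin{definition}
A drop is a compact embedded surface that satisfies (\ref{laplace}). By a circle we mean a horizontal circle centred on the $x_3$-axis.
\end{definition}

On a solution of (\ref{laplace}), the derivative of $F-2H$ under a variation with normal part $un$ is
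$$L[u]=\Delta u+\big(|\sigma|^2+2ar\langle e_r,n\rangle\big)u,$$
where $\sigma$ is the second fundamental form. Translations give
\begin{equation}\label{transl}
L[n_3]=0,\qquad L[n_1]=2ax_1 .
\end{equation}
Solutions of (\ref{laplace}) are analytic in the interior. Hence, if a drop bounded by a circle shares an open piece with an axisymmetric surface, then $\langle n,re_\theta\rangle$ vanishes identically and the drop is axisymmetric.

If $a=b=0$, the function $x_3$ is harmonic and a drop bounded by a circle is a planar disc. We discard this case. A change of orientation replaces $(a,b)$ by $(-a,-b)$, so we may assume that
\begin{equation}\label{normal}
27a+2b^3>0,\qquad\mbox{or}\qquad 27a+2b^3=0\ \mbox{ and }\ a<0<b .
\end{equation}
Let
$$v(r)=\frac14 r(ar^2+2b),\qquad\mbox{so that}\qquad rF=v+rv' .$$
If $ab\geq0$, then $v$ is increasing. If $ab<0$, it has one positive critical point, where $v^2=-2b^3/(27a)$. It follows from (\ref{normal}) that there is $c>0$ with
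$$v(c)=1,\qquad |v|<1\ \mbox{ on }[0,c).$$
Moreover $v'(c)>0$ if $27a+2b^3>0$. If $27a+2b^3=0$, then $v'(c)=0$ and $v'<0$ on $(c,\infty)$.

The graph of
$$U(r)=-\int_0^r\frac{v}{\sqrt{1-v^2}},\qquad 0\leq r<c,$$
with the normal $n=ve_r+\sqrt{1-v^2}\,E_3$, has principal curvatures $v'$ and $v/r$, and so it satisfies (\ref{laplace}). If $27a+2b^3=0$, then $U$ decreases to $-\infty$ as $r\to c$. If $27a+2b^3>0$, then $U(c)$ is finite. In this case the graph and its reflection about $x_3=U(c)$ form an analytic immersed sphere $S$ that satisfies (\ref{laplace}); see \cite[Section 4]{lo}.

On $S$ minus its poles we use conformal coordinates $(\theta,y)$, $y\in\R$, in which the metric is $r(y)^2(d\theta^2+dy^2)$ and the graph of $U$ is $\{y>0\}$. Then
$$r^2L=\partial_\theta^2+\partial_y^2+V(y),\qquad V=(rv')^2+v^2+2ar^3v=O(e^{-2|y|}).$$
The function $n_3(y)$ is odd, and positive for $y>0$. With $\bar v(y)=v(r(y))$, equations (\ref{transl}) read
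\begin{equation}\label{odes}
n_3''+Vn_3=0,\qquad \bar v''+(V-1)\bar v=2ar^3 .
\end{equation}
The multiples of $n_3$ are the only solutions of the first equation that are bounded at $+\infty$, and the same holds at $-\infty$.

\section{Symmetry of drops bounded by a circle}\label{s-symmetry}

Let $M$ be a drop bounded by a circle $\Gamma\subset\{x_3=0\}$ of radius $R$, and let $D$ be the open planar disc bounded by $\Gamma$. As in \cite{ba,lo}, we compare $M$ with translates of a graph. Since $F$ may change sign, we need to know the direction of $n$ at a point of contact. For this we pass to the universal covering $\Omega$ of $\R^3\setminus\Gamma$, on which
$$\tau=\arg\,(R^2-|x|^2+2iRx_3)$$
is a well-defined real function. The lifts of $D$ are the level sets $\tau\in2\pi\mathbb Z$.

A loop in $M\setminus\Gamma$ can be pushed off $M$, so it does not link $\Gamma$. Thus $M\setminus\Gamma$ lifts to a properly embedded surface $\widetilde M\subset\Omega$, on which $\tau$ is bounded. This surface divides $\Omega$ into two components $\Omega^-$ and $\Omega^+$, and we let $n$ point into $\Omega^+$. The lift to a line of a small loop around $\Gamma$ crosses $\widetilde M$ exactly once. Hence, for large $C$, the connected sets $\{\tau<-C\}$ and $\{\tau>C\}$ lie in different components. After reflecting $M$ about $x_3=0$, we may suppose that the first one lies in $\Omega^-$.

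The exterior of a large ball containing $M$ has lifts $O_j$, $j\in\mathbb Z$, with $|\tau-(2j+1)\pi|<\pi/2$ on $O_j$. Each of them lies in one component. We choose the lift $\widetilde M$ so that
\begin{equation}\label{far}
O_{-1}\subset\Omega^-,\qquad O_j\subset\Omega^+\quad\mbox{for all }j\geq0 .
\end{equation}
Let $\ell$ be the lift of the $x_3$-axis on which $|\tau|<\pi$. It goes upwards from $O_{-1}$ to $O_0$.

\begin{theorem}\label{t-cylinder}
Assume $27a+2b^3>0$. A drop bounded by a circle and contained in the solid cylinder $r\leq c$ is axisymmetric.
\end{theorem}

\begin{proof}
Let $G_t$ be the graph of $U(r)-U(R)+t$ over $r\leq c$. For $t>0$, let $K_t$ be the part of the solid cylinder on or above $G_t$. For $t<0$, let it be the part on or below $G_t$. These sets are contractible and miss $\Gamma$, and we lift them so that they meet $\ell$. For large $|t|$ we have $K_t\subset\Omega^+$ if $t>0$ and $K_t\subset\Omega^-$ if $t<0$. If this holds for all $t\neq0$, then $G_0\cap\{r<R\}\subset M$, and we are done.

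Otherwise, coming from $t=+\infty$ or from $t=-\infty$, we find a first contact with $\widetilde M$ at some point $q\in G_t$, $t\neq0$. If $r(q)<c$, then $n(q)$ points upwards in both cases. By the maximum principle, $M$ and $G_t$ agree near $q$.

Suppose that $r(q)=c$. Then $M$ is tangent to the cylinder at $q$. This is impossible for $t<0$, because the points of $M$ just below $q$ would have been reached earlier. For $t>0$, consider the open half-space beyond the tangent plane at $q$. It misses $M$, and its lift adjacent to $K_t$ meets $O_0$, so this lift lies in $\Omega^+$. Thus $n(q)=e_r$, which is also the normal of $G_t$. By Hopf's boundary lemma, $M$ and $G_t$ again share an open piece.
\end{proof}

\begin{theorem}\label{t-critical}
If $27a+2b^3=0$, every drop bounded by a circle is axisymmetric.
\end{theorem}

\begin{proof}
Suppose that $M$ is not axisymmetric, and consider the closed convex sets $\{r<c,\ x_3\leq U(r)+t\}$. While they miss $\Gamma$, we lift them so that they meet $\ell$. For very negative $t$ the lift lies in $\Omega^-$. By the maximum principle, it stays in $\Omega^-$ as long as the set misses $\Gamma$.

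If $R\geq c$, this gives $\ell\subset\Omega^-$, contrary to (\ref{far}). Hence $R<c$, and the disc $\{\tau=0\}$ is contained in $\Omega^-$. So $\tau$ has a fixed sign on $\widetilde M$. If the sign were negative, the connected set $\{\tau\geq0\}$ would lie in $\Omega^-$. Therefore $\tau>0$ on $\widetilde M$.

Let $q\in\widetilde M$ be a point where $r$ attains its maximum $\rho$ on $M$, assuming that $\rho\geq c$. The half-space beyond the tangent plane at $q$ misses $\overline D$. Its lift at $q$ therefore stays in $\{\tau>0\}$ and meets some $O_j$ with $j\geq0$. By (\ref{far}), $n(q)=e_r$. Comparison with the cylinder $r=\rho$ gives
$$1\leq\rho F(\rho)=v(\rho)+\rho v'(\rho),$$
and so $\rho=c$. But the cylinder $r=c$ satisfies (\ref{laplace}). By the maximum principle it contains $M$, which contradicts $R<c$.

Thus $M\subset\{r<c'\}$ for some $c'<c$. The first two paragraphs of the previous proof, with $c'$ in place of $c$, show that $M$ is axisymmetric.
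\end{proof}

As a consequence, in a range of the constants the drop in L\'opez's theorem need not lie on one side of the plane.

\begin{corollary}
Let $M$ be a drop bounded by $\Gamma$ and disjoint from $D$. Suppose that $a<0$ and $27a+2b^3\leq0$ for the Gauss map that points into the domain enclosed by $M\cup D$. Then $M$ is axisymmetric.
\end{corollary}

\begin{proof}
We may assume that $27a+2b^3<0$. Let $c$ be the radius associated with $(-a,-b)$. Then $v<1$ everywhere, $v(c)=-1$, and $v'<0$ on $[c,\infty)$. The flux inequality $|v(R)|\leq1$ of \cite[Corollary 1]{lo} gives $R\leq c$. If $\rho=\max_Mr>R$, then $v(\rho)+\rho v'(\rho)\geq1$ as above, so $v'(\rho)>0$ and $\rho<c$. Theorem \ref{t-cylinder} now applies.
\end{proof}

\section{Non-axisymmetric discs}\label{s-disc}

For $a>0$ we expect a large drop to lean to one side. Related losses of symmetry were computed numerically for captive drops by Brown and Scriven \cite{bs}.

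\begin{theorem}\label{t-disc}
Let $a>0$ and $27a+2b^3>0$. Every neighbourhood of $S$ contains non-axisymmetric drops of genus zero bounded by circles. If $b\geq0$, they lie on one side of the plane of the boundary, and the mass center of the enclosed domain is not on the axis.
\end{theorem}

\begin{proof}
Let $\phi$ solve $\phi''+(V-1)\phi=0$ with $\phi\sim e^{-y}$ at $+\infty$. By Sturm comparison with $n_3$, $\phi>0$ on $[0,\infty)$. Let $(-l,l)$, $l\leq\infty$, be the maximal interval on which $\bar v>0$. We claim that $\phi$ vanishes in $(-l,0)$.

If not, $W=\bar v'\phi-\bar v\phi'$ satisfies $W'=2ar^3\phi>0$ on $(-l,l)$ by (\ref{odes}), and its limit at $l$ is non-positive. Hence $(\phi/\bar v)'=-W/\bar v^2\geq\delta/\bar v^2$ on $(-l,0]$ for some $\delta>0$. The integral of $\bar v^{-2}$ diverges at $-l$, so $\phi$ becomes negative, a contradiction.

Let $y_1\in(-l,0)$ be the largest zero of $\phi$. The cap $\{y\geq y_1\}$ is embedded, because $U>U(c)$ on $[r(y_1),c)$. On this cap, the Dirichlet kernel of $L$ on functions even in $\theta$ is spanned by $u_1=\phi\cos\theta$. Indeed, the constant Fourier mode is excluded by $n_3(y_1)\neq0$, and the modes $\cos j\theta$, $j\geq2$, by Sturm comparison with $\phi$.

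For $y_0$ near $y_1$, parametrize $\{y\geq y_0\}$ by $z=e^{y_0-y+i\theta}$ in the closed unit disc. Let $u\in C^{2,1/2}$ be small, even in $\theta$ and zero on the boundary. Define $\mathcal F(y_0,u)\in C^{0,1/2}$ as the value of $F-2H$ on the normal graph of $u$, multiplied by the smooth positive function $r(y)^2/|z|^2$. Then $\mathcal F(y_0,0)=0$ and
$$D_u\mathcal F(y_0,0)=\Delta_z+|z|^{-2}V(y_0-\log|z|).$$
At $y_1$ this operator has kernel $\R u_1$ and range $u_1^\perp$. Its derivative with respect to $y_0$ takes $u_1$ out of the range, since
$$\int_{y_1}^\infty V'\phi^2\,dy=2\int_{y_1}^\infty\phi'\phi''\,dy=-\phi'(y_1)^2\neq0 .$$
These are the hypotheses of the Crandall--Rabinowitz theorem \cite{cr}. It gives zeros $(y_0(\epsilon),\epsilon u_1+o(\epsilon))$ of $\mathcal F$ with $y_0(\epsilon)\to y_1$. For small $\epsilon$ they define drops $M_\epsilon$ bounded by circles.

The integral $\frac12\int x_1^2n_1$ vanishes on axisymmetric surfaces, and its first variation with fixed boundary is $\int x_1u$. Since $\int x_1u_1>0$, it does not vanish on $M_\epsilon$ for small $\epsilon\neq0$. If $b\geq0$, the cap lies above the plane of its boundary and is transverse to it, and the same holds for $M_\epsilon$. The integral above then equals the integral of $x_1$ over the enclosed domain.
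\end{proof}

\section{Jacobi fields on a branched surface}\label{s-jacobi}

In this section and the next we assume that $a\leq0$ and $27a+2b^3>0$. Then $0<rv'\leq v\leq1$ on $(0,c]$. Thus $S$ is convex and embedded, and
\begin{equation}\label{V2}
V\leq2 .
\end{equation}
For $a=0$, $S$ is a round sphere and $V=2/\cosh^2y$.

Fix an integer $k\geq2$. Let $G$ be the dihedral group generated by the reflections about the vertical planes $\theta=0$ and $\theta=\pi/k$. The word invariant refers to $G$. Given $\lambda=(y_0,\vartheta)$ with $y_0>0$ and $0<\vartheta<\pi/k$, divide the circle $\Gamma_\lambda=\{y=y_0\}\subset S$ into the sets
$$I=\{\mbox{dist}(\theta,\tfrac{2\pi}{k}\mathbb Z)\leq\vartheta\},\qquad
J=\{\mbox{dist}(\theta,\tfrac{2\pi}{k}\mathbb Z)\geq\vartheta\}.$$
Each consists of $k$ closed arcs. Let $\Sigma_0$ be the closed cap $\{y\leq y_0\}$, and let $\Sigma_1,\Sigma_2$ be two copies of the closed cap $\{y\geq y_0\}$.

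\begin{definition}
The surface $\Sigma(\lambda)$ is obtained by attaching $\Sigma_0$ to $\Sigma_1$ along $I$ and to $\Sigma_2$ along $J$. We denote by $f:\Sigma(\lambda)\to S$ the natural map. The $2k$ points over $I\cap J$ are the branch points.
\end{definition}

The group $G$ acts on $\Sigma(\lambda)$, transitively on the branch points. Let $p$ be the branch point with $\theta=\vartheta$. Around $p$ the sheets follow one another in the order $\Sigma_1,\Sigma_0,\Sigma_2$, with total angle $3\pi$. We take there the boundary chart $w=s+it$, $t\geq0$, defined by
\begin{equation}\label{chart}
(\theta-\vartheta)+i(y-y_0)=w^3 .
\end{equation}
Thus $\Sigma(\lambda)$ is a compact Riemann surface with smooth boundary, and $f$ is conformal. The boundary consists of $J\subset\Sigma_1$ and $I\subset\Sigma_2$, and $f$ maps it homeomorphically onto $\Gamma_\lambda$. There are $2k$ vertices, $4k$ edges and $3$ faces, so the genus is $k-1$.

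On the invariant functions of $H^1_0(\Sigma(\lambda))$ consider the form
$$Q(u)=\sum_{i=0}^2\int_{\Sigma_i}(u_\theta^2+u_y^2-Vu^2)\,d\theta\,dy .$$
By a Jacobi field we mean an element of its null space. Near $p$ a Jacobi field satisfies $\Delta_wu+9|w|^4Vu=0$, so it is analytic in $(s,t)$ up to the boundary.

\begin{lemma}\label{l-simple}
The space of Jacobi fields has dimension at most one. For fixed $y_0$, it is trivial if $\vartheta$ is small enough.
\end{lemma}

\begin{proof}
Let $u$ be a Jacobi field and let $\alpha_i$ be its mean value on $\partial\Sigma_i$. Then $\alpha_0=\alpha_1+\alpha_2$. On $\Sigma_i$ we have
$$u=\alpha_i\,n_3(y)/n_3(y_0)+\tilde u_i,$$
where $\tilde u_i$ contains only Fourier modes of order at least $k$. Put $e_i^2=\int_{\Sigma_i}|\nabla\tilde u_i|^2$ and $\gamma=n_3'(y_0)/n_3(y_0)$.

The first summand contributes $2\pi\gamma\alpha_0^2$ to $Q(u)$ if $i=0$, and $-2\pi\gamma\alpha_i^2$ if $i=1,2$. By (\ref{V2}) and $k^2\geq4$, the second contributes at least $e_i^2/2$. Hence
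\begin{equation}\label{coercive}
0=Q(u)\geq\tfrac12(e_0^2+e_1^2+e_2^2)+4\pi\gamma\,\alpha_1\alpha_2 .
\end{equation}
If $\alpha_1=0$, all the $\tilde u_i$ vanish. Then $\alpha_2=0$ by the boundary condition, and $u=0$. This proves the first statement.

The trace inequality gives $\|\tilde u_i\|_{L^4(\partial\Sigma_i)}\leq Ce_i$, with $C$ independent of $\vartheta$. Write $|I|=2k\vartheta$. Since $u=0$ on $I\subset\Sigma_2$ and on $J\subset\Sigma_1$,
$$|I|^{1/4}|\alpha_2|\leq Ce_2,\qquad
(2\pi-|I|)\,|\alpha_1|=\Big|\int_I\tilde u_1\,d\theta\Big|\leq C|I|^{3/4}e_1 .$$
For small $\vartheta$ we get $|\alpha_1\alpha_2|\leq C'|I|^{1/2}e_1e_2$, and (\ref{coercive}) forces $u=0$.
\end{proof}

The reflection $\iota:\theta\mapsto\pi/k-\theta$ induces an isomorphism of $\Sigma(y_0,\vartheta)$ onto $\Sigma(y_0,\pi/k-\vartheta)$ that exchanges $\Sigma_1$ and $\Sigma_2$. In the chart (\ref{chart}) it is $w\mapsto-\bar w$. For $\vartheta_*=\pi/(2k)$ it is a symmetry of the surface.

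\begin{lemma}\label{l-field}
There are $y_*>0$ and a Jacobi field $u_*$ on $\Sigma(y_*,\vartheta_*)$ such that
\begin{enumerate}
\item $u_*>0$ on $\Sigma_1\setminus J$ and $u_*<0$ on $\Sigma_2\setminus I$;
\item $u_*=\kappa\im w^2+O(|w|^3)$ near $p$, with $\kappa>0$.
\end{enumerate}
In particular, $u_*$ takes different values at any two distinct points with the same image under $f$.
\end{lemma}

\begin{proof}
Consider the region of $S$
$$\{0\leq\theta\leq\pi/k,\ y\geq y_0\}\cup\{0\leq\theta\leq\vartheta_*,\ y\leq y_0\}.$$
Impose the Dirichlet condition on $\{y=y_0,\ \theta\geq\vartheta_*\}$ and $\{\theta=\vartheta_*,\ y\leq y_0\}$, and the Neumann condition on the other sides. The first eigenvalue of $-L$ depends continuously on $y_0$.

For $y_0=0$ the eigenvalue is negative, because $\max(n_3,0)$ is admissible, has $Q=0$ and is not an eigenfunction. For large $y_0$ it is positive. Indeed, on the part $y\leq y_0$ we have $\int u_\theta^2\geq k^2\int u^2$. So this part contributes to $Q$ at least half of its Dirichlet integral, which also controls the $L^2$ norm of $u$ on $y=y_0$. On the part $y\geq y_0$ we use
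$$u(\theta,y)^2\leq2u(\theta,y_0)^2+2(y-y_0)\int_{y_0}^\infty u_y^2\,dy .$$
It shows that the integral of $Vu^2$ there is at most $Ce^{-2y_0}$ times the total Dirichlet integral.

Thus the eigenvalue vanishes at some $y_*>0$. We regard the region as a subset of $\Sigma_1\cup\Sigma_0$, and extend its positive eigenfunction to be invariant under $G$ and odd under $\iota$. This gives a Jacobi field $u_*$, and the first property follows from the strong maximum principle.

In the chart $w$ the region is the quadrant $s,t\geq0$. The leading term of $u_*$ at $p$ is a homogeneous harmonic polynomial that vanishes on the sides of the quadrant and is non-negative inside. Hence it is a positive multiple of $\im w^2$.
\end{proof}

Put $\lambda_*=(y_*,\vartheta_*)$ and $\Sigma=\Sigma(\lambda_*)$. We transfer the nearby surfaces to $\Sigma$. Choose invariant vector fields $Z_1,Z_2$ on $S$ that vanish near the poles, such that $Z_1=\partial_y$ near $\Gamma_{\lambda_*}$, and $Z_2$ is everywhere a multiple of $\partial_\theta$ and equals $\partial_\theta$ near $f(p)$. In the coordinates $(\theta,y)$ define
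\begin{equation}\label{flambda}
f_\lambda=\big(\mbox{id}+(y_0-y_*)Z_1+(\vartheta-\vartheta_*)Z_2\big)\circ f .
\end{equation}
For $\lambda$ near $\lambda_*$, this identifies $\Sigma$ with $\Sigma(\lambda)$ and preserves the chart $w$.

Choose invariant metrics $g_\lambda$ on $\Sigma$, smooth in $\lambda$ and equal to $|dw|^2$ near $p$, for which $f_\lambda$ is conformal. The form $Q$ becomes $-\int uL_\lambda[u]\,dA_{g_\lambda}$, where $L_\lambda$ is $\Delta_{g_\lambda}$ plus a smooth potential. By Lemmas \ref{l-simple} and \ref{l-field}, $-L_\lambda$ has exactly one invariant Dirichlet eigenvalue $\Lambda(\lambda)$ near $0$, and it is simple. This eigenvalue and its unit eigenfunction $u_\lambda$ are smooth in $\lambda$, and we normalize so that $u_{\lambda_*}=u_*$. Let
$$\beta(\lambda)=\partial_tu_\lambda(p).$$
We have $\Lambda(\lambda_*)=\beta(\lambda_*)=0$.

\begin{lemma}\label{l-cross}
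We have $\partial\Lambda/\partial y_0>0$ at $\lambda_*$, so that near $\lambda_*$ the set $\{\Lambda=0\}$ is a curve $y_0=y_0(\vartheta)$. Along this curve, $\beta$ takes both signs in every neighbourhood of $\lambda_*$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda(\lambda)=\beta(\lambda)=0$ and write $u=u_\lambda$. Let $Z$ be the velocity field on $S$ of the deformation (\ref{flambda}) when one of the two parameters varies. The corresponding derivative of $\Lambda$ is the derivative of $Q(u)$. In the flat coordinates $(\theta,y)$, it is the integral of
$$(|\nabla u|^2-Vu^2)\operatorname{div}Z-2DZ(\nabla u,\nabla u)-u^2Z(V)
=\operatorname{div}\big((|\nabla u|^2-Vu^2)Z-2Z(u)\nabla u\big).$$
Remove the half-discs $|w|<\delta$ around the branch points. As $\beta=0$, the flat gradient of $u$ is $O(\delta^{-1})$ on $|w|=\delta$, an arc of flat length $3\pi\delta^3$. These arcs contribute nothing in the limit, and the divergence theorem gives
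\begin{equation}\label{hadamard}
\frac{\partial\Lambda}{\partial y_0}=\int_{\partial\Sigma}u_y^2\,d\theta>0,\qquad
\frac{\partial\Lambda}{\partial\vartheta}=0 .
\end{equation}
This proves the first statement.

Assume that $\beta$ vanishes identically on the curve near $\lambda_*$. By (\ref{hadamard}), $y_0(\vartheta)$ is constant. Hence the set $\mathcal E$ of those $\vartheta\in(0,\pi/k)$ for which $\Sigma(y_*,\vartheta)$ has a non-zero Jacobi field contains an interval.

Now use the maps (\ref{flambda}) around an arbitrary point $(y_*,\vartheta_0)$, keeping $y_0=y_*$. They turn $Q$ into a family of forms on a fixed Hilbert space that is analytic in $\vartheta$. Each form is the sum of a coercive one and a compact one. So $\mathcal E$ is locally the zero set of an analytic determinant, and consequently $\mathcal E=(0,\pi/k)$. This contradicts Lemma \ref{l-simple}.

Thus $\beta\neq0$ at points of the curve arbitrarily close to $\lambda_*$. The isomorphism $\iota$ shows that the curve is symmetric under $\vartheta\mapsto\pi/k-\vartheta$. The eigenfunctions at symmetric points correspond up to a factor, which is close to $-1$ because $u_*$ is odd. Since $\iota$ preserves $t$, the values of $\beta$ at these points have opposite signs.
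\end{proof}

\begin{remark}
The condition $k\geq2$ is essential. If $k=1$ and $a=0$, the test function $\max(n_1,0)$ shows that the eigenvalue in the proof of Lemma \ref{l-field} is negative for every $y_0$. This agrees with the rigidity of discs \cite{es,mn}.
\end{remark}

\section{Embedded surfaces of positive genus}\label{s-genus}

\begin{theorem}\label{t-genus}
Let $a\leq0$ and $27a+2b^3>0$. For every $k\geq2$, every neighbourhood of $S$ contains a $G$-invariant drop of genus $k-1$ bounded by a circle.
\end{theorem}

The proof takes four lemmas. We solve an elliptic system for a map $X:\Sigma\to\R^3$ near $f$, and then show that the solution is conformal and an embedding.

Give $\Sigma$ any invariant conformal structure. We call a quadratic differential $q$ admissible if it is holomorphic except for at most simple poles at the branch points, it is real along $\partial\Sigma$, and the tensor $\re q$ is invariant.

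\begin{lemma}\label{l-quadratic}
The admissible differentials form a real vector space of dimension three. An admissible differential that vanishes to second order at $p$ is zero.
\end{lemma}

\begin{proof}
The part $0\leq\theta\leq\pi/k$ of $\Sigma$ is a fundamental domain for $G$. It consists of three sectors joined in a chain, so it is a disc. It has five corners: the three poles, with angle $\pi/k$, and the two ends of its arc of $\partial\Sigma$, with angle $\pi/2$. Map it conformally onto the upper half-plane, so that $p$ and the corners go to finite points $z_0$ and $z_1,\dots,z_5$.

Invariance means that $q$ is real along the meridian sides and extends across them by reflection. At a corner of angle $\pi/j$, the differential $(z-z_i)^ldz^2$ has order $j(l+2)-2$ on $\Sigma$. As $j\geq2$, this is non-negative exactly when $l\geq-1$. Hence the admissible differentials are
$$\frac{P(z)\,dz^2}{(z-z_0)(z-z_1)\cdots(z-z_5)},$$
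with $P$ a real polynomial of degree at most two. A double zero of $q$ at $p$ is a triple zero of $P$.
\end{proof}

Let $q_1,q_2,q_3$ be a basis for the structure of $g_{\lambda_*}$. Choose smooth invariant symmetric tensors $h_1,h_2,h_3$, with compact support in the interior of $\Sigma$, such that
\begin{equation}\label{dual}
\int_\Sigma\langle h_i,\re q_j\rangle\,dA=\delta_{ij}
\end{equation}
for this metric. For small $m\in\R^3$ put $g=g_\lambda+\sum m_ih_i$.

Let $X:\Sigma\to\R^3$ be a $G$-equivariant map close to $f$ in $C^{4,1/2}$. We write $X_1,X_2$ for its derivatives in a positive $g$-orthonormal frame, and $X_\nu$ for its normal derivative along $\partial\Sigma$. The orientation is that of $(\theta,y)$. Let $\{e_\theta,\eta,n\}$ be the frame of $S$ at the point of $\Gamma_\lambda$ with the same angle $\theta$ as $X$, where $\eta$ is the unit vector in the direction of $\partial_y$. On the boundary near $p$ define three functions of $s$:
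$$T=\langle X_s,e_\theta\rangle,\qquad A=\langle X_t,\eta\rangle,\qquad B=\langle X_t,n\rangle .$$
For $X=f_\lambda$ we have $T=A=3r(y_0)s^2$ and $B=0$.

Put $n_\lambda=n\circ f_\lambda$. Given $(\lambda,\epsilon)$, we consider the following system in the unknowns $X$, $m\in\R^3$ and $\mu\in\R$:
\begin{gather}
\Delta_gX+F(X)\,X_1\wedge X_2=\mu\,u_\lambda n_\lambda\quad\mbox{on }\Sigma,\label{s1}\\
X\in\Gamma_\lambda,\qquad\langle X_\nu,e_\theta\rangle=0\quad\mbox{on }\partial\Sigma,\label{s2}\\
\theta(X(p))=\vartheta,\qquad (T+A)(0)=(T+A)'(0)=0,\label{s3}\\
\int_\Sigma\langle X-f_\lambda,n_\lambda\rangle\,u_\lambda\,dA_{g_\lambda}=\epsilon .\label{s4}
\end{gather}
The condition $X\in\Gamma_\lambda$ stands for two equations, which prescribe $r(X)$ and $x_3(X)$. For $\epsilon=0$ we have the solution $(f_\lambda,0,0)$.

\begin{lemma}\label{l-linear}
Let $(Y,\dot m,\dot\mu)$ satisfy the linearization of (\ref{s1})--(\ref{s2}) at $(f_\lambda,0,0)$. Then $u=\langle Y,n_\lambda\rangle$ satisfies
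\begin{equation}\label{normalpart}
L_\lambda[u]=\dot\mu\,u_\lambda,\qquad u=0\ \mbox{ on }\partial\Sigma .
\end{equation}
Moreover, for $\lambda=\lambda_*$ the linearization of (\ref{s1})--(\ref{s4}) with respect to $(X,m,\mu)$ is an isomorphism between the corresponding equivariant H\"older spaces.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the trace-free part, with respect to $g$, of the tensor $\langle dX,dX\rangle$. For every map $X$,
\begin{equation}\label{stress}
\operatorname{div}_g\mathcal T=\langle\Delta_gX,dX\rangle=\langle\Delta_gX+F(X)X_1\wedge X_2,dX\rangle .
\end{equation}
Condition (\ref{s2}) implies that the mixed component of $\mathcal T$ vanishes along $\partial\Sigma$.

At $f_\lambda$ we have $\mathcal T=0$, and $n_\lambda$ is orthogonal to $df_\lambda$. Hence the variation $\dot{\mathcal T}$ is trace-free and divergence-free, with no mixed component on the boundary. That is, it is the real part of an admissible differential. Near $p$ the metric does not vary and $df_\lambda=O(|w|^2)$, so $\dot{\mathcal T}=O(|w|^2)$. By Lemma \ref{l-quadratic}, $\dot{\mathcal T}=0$.

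Away from the branch points, $g$ is therefore conformal to the induced metric up to first order. For a conformal immersion, the left side of (\ref{s1}) is the unit normal multiplied by $F-2H$ and by the conformal factor. Its variation is thus $L_\lambda[u]n_\lambda$. This proves the equation in (\ref{normalpart}). On the boundary $Y$ is parallel to $e_\theta$, so $u=0$ there.

Now let $\lambda=\lambda_*$. Up to lower order terms, the linearization of (\ref{s1})--(\ref{s2}) in $X$ is $\Delta-1$, with Dirichlet conditions for the components along $e_r$ and $E_3$ and a Neumann condition for the component along $e_\theta$. This problem is invertible by the Lax--Milgram theorem and Schauder theory, and it commutes with $G$. We have added four scalar unknowns and four scalar equations. So the full linearization is Fredholm of index zero, and it suffices to prove that it is injective.

Let $(Y,\dot m,\dot\mu)$ be in the kernel. Multiplying (\ref{normalpart}) by $u_*$ and integrating gives $\dot\mu=0$. Then $u$ is a multiple of $u_*$, and (\ref{s4}) gives $u=0$. Hence $Y=df(\xi)$ away from the branch points, for an invariant vector field $\xi$ tangent to $\partial\Sigma$. The equation $\dot{\mathcal T}=0$ says that
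\begin{equation}\label{lie}
\mathcal L_\xi g-\sum\dot m_ih_i\quad\mbox{is a pointwise multiple of }g .
\end{equation}

In particular, $\xi=\xi(w)\partial_w$ is holomorphic in a punctured neighbourhood of $p$. The function $\varphi=3w^2\xi(w)$ represents $Y$ in the coordinate $\theta+iy$. It is bounded and real on the real axis, so it is holomorphic at $0$. Thus, near $p$, $Y$ is the variation field of the maps into $S$ obtained by replacing $w^3$ with $w^3+\delta\varphi(w)$ in (\ref{chart}). For these maps,
$$\theta(X(p))=\vartheta_*+\delta\varphi(0),\qquad T=A=r(y_*)\big(3s^2+\delta\varphi'(s)\big).$$
The linearization of (\ref{s3}) gives $\varphi(0)=\varphi'(0)=\varphi''(0)=0$. Therefore $\xi$ extends to the branch points and vanishes there.

We pair (\ref{lie}) with $\re q_j$ and integrate by parts. There is no term on $\partial\Sigma$, because $\xi$ is tangent and $q_j$ is real. There is none at the branch points, because $|\xi||q_j|$ is bounded. By (\ref{dual}), $\dot m=0$. Now $\xi$ extends to a holomorphic vector field on the double of $\Sigma$, which has genus $2k-2\geq2$. So $\xi=0$ and $Y=0$.
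\end{proof}

\begin{lemma}\label{l-solutions}
There is a sequence of solutions of (\ref{s1})--(\ref{s4}), with $\lambda\to\lambda_*$ and $0<\epsilon\to0$, such that $\mu=0$, $B(0)=0$, $X$ is conformal with respect to $g$, and
\begin{equation}\label{convergence}
(X-f_\lambda)/\epsilon\to Y\ \mbox{ in }C^4,\qquad\langle Y,n\circ f\rangle=u_* .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l-linear} and the implicit function theorem, the system has a solution $(X,m,\mu)$ that depends smoothly on $(\lambda,\epsilon)$ near $(\lambda_*,0)$ and equals $(f_\lambda,0,0)$ for $\epsilon=0$.

Differentiate with respect to $\epsilon$ at $\epsilon=0$. The normal part $u$ satisfies (\ref{normalpart}) and $\int uu_\lambda=1$. Hence $u=u_\lambda$ and $\dot\mu=-\Lambda(\lambda)$. As $df_\lambda$ and $dn_\lambda$ vanish at $p$, the derivative of $B(0)$ is $\partial_tu_\lambda(p)$. Thus $\mu/\epsilon$ and $B(0)/\epsilon$ extend smoothly to $\epsilon=0$, with values $-\Lambda(\lambda)$ and $\beta(\lambda)$.

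By Lemma \ref{l-cross}, the equation $\mu/\epsilon=0$ determines $y_0$ as a smooth function of $(\vartheta,\epsilon)$. After this substitution, the same lemma gives two values of $\vartheta$, as close to $\vartheta_*$ as we wish, at which $B(0)/\epsilon$ has opposite signs for $\epsilon=0$. The signs persist for small $\epsilon>0$, and then $B(0)=0$ for some $\vartheta$ in between. This produces the sequence, and (\ref{convergence}) follows from smooth dependence.

It remains to prove conformality. Since $\mu=0$, equations (\ref{stress}) and (\ref{s2}) show that the differential $\langle X_w,X_w\rangle\,dw^2$, defined in the conformal charts of $g$, is admissible. On the boundary near $p$,
$$4\langle X_w,X_w\rangle=(T-A)(T+A)-B^2=O(s^2),$$
by (\ref{s3}) and $B(0)=0$. By Lemma \ref{l-quadratic}, it vanishes identically.
\end{proof}

\begin{lemma}\label{l-embedded}
All but finitely many maps $X$ of this sequence are embeddings.
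\end{lemma}

\begin{proof}
All limits are taken along the sequence. Let $d$ be the signed distance from $X$ to $S$. By (\ref{convergence}), $d/\epsilon\to u_*$ in $C^4(\Sigma)$. Near $p$, let $\zeta$ be the value of $(\theta-\vartheta)+i(y-y_0)$ at the point of $S$ nearest to $X$. Then $(\zeta,d)$ are coordinates for $X$, and $\zeta=w^3+O(\epsilon)$ in $C^4$.

\emph{Expansion at a branch point.} Write $R=r(y_0)$ and $R_*=r(y_*)$. Along $t=0$ we have
$$d=0,\qquad d_t=B,\qquad\zeta_s=T/R,\qquad\zeta_t=iA/R,$$
and $\zeta(0)=0$. By (\ref{s3}) and $B(0)=0$, we can write
$$T+A=s^2\psi_1(s),\qquad B=\epsilon s\,\psi_2(s).$$
Here $\psi_1\to6R_*$ in $C^1$, $\psi_2$ is bounded in $C^1$, and $\psi_2(0)\to2\kappa$. Conformality gives $T-A=\epsilon^2\psi_2^2/\psi_1$. Therefore
$$T(0)=-A(0)=\epsilon^2\Big(\frac{\kappa^2}{3R_*}+o(1)\Big),\qquad T'(0)=-A'(0)=O(\epsilon^2).$$
This determines the first derivatives of $\zeta$ at $0$, and shows that $\zeta_{ss}(0)$ and $\zeta_{st}(0)$ are $O(\epsilon^2)$. By (\ref{s1}), $\Delta_w\zeta$ is quadratic in the first derivatives of $(\zeta,d)$, so $\zeta_{tt}(0)=O(\epsilon^2)$ too. Moreover $d$ and its gradient vanish at $0$. With $\kappa_0=\kappa^2/(3R_*^2)>0$, Taylor's formula yields
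\begin{align*}
\zeta&=w^3+\epsilon^2(\kappa_0+o(1))\,\bar w+O(\epsilon^2|w|^2+\epsilon|w|^3),\\
d/\epsilon&=\kappa\im w^2+o(1)|w|^2+O(|w|^3),
\end{align*}
together with the corresponding estimates for the first derivatives.

Consequently, if $\rho\to0$, $\rho\geq\epsilon$ and $\kappa_0\epsilon^2/\rho^2\to e$, then
\begin{equation}\label{blowup}
\Big(\frac{\zeta(\rho w)}{\rho^3},\frac{d(\rho w)}{\epsilon\rho^2}\Big)\longrightarrow
E_e(w)=(w^3+e\bar w,\ \kappa\im w^2)
\end{equation}
in $C^1$ on the closed unit half-disc. For $e>0$, the map $E_e$ parametrizes half of Enneper's surface, up to a linear change of coordinates.

\emph{The limit maps.} We claim that $E_e$ is injective on $\{t\geq0\}$ for every $e\geq0$. Its last component determines $\chi=st$. If $\chi\neq0$, then
$$\im(w^3+e\bar w)=3\chi^2/t-t^3-et$$
is strictly decreasing in $t>0$, so it determines $t$ and then $s$. If $\chi=0$, then $w^3+e\bar w$ equals $s^3+es$ on the real axis and $-i(t^3+et)$ on the positive imaginary axis, and again it determines $w$.

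Also, $E_e$ is an immersion unless $e=0$ and $w=0$. This is clear at $w=0$. For $w\neq0$, a vector in the kernel of $dE_e$ is a multiple of $(s,-t)$. The derivative of $w^3+e\bar w$ in that direction has imaginary part $t(3s^2+3t^2+e)$, and it equals $s(3s^2+e)$ if $t=0$. So it does not vanish.

\emph{Conclusion.} Suppose that, along a subsequence, $X(q)=X(q')$ with $q\neq q'$. We may assume that $q\to q_\infty$ and $q'\to q'_\infty$. Then $f(q_\infty)=f(q'_\infty)$, and $d/\epsilon\to u_*$ gives $u_*(q_\infty)=u_*(q'_\infty)$. By Lemma \ref{l-field}, $q_\infty=q'_\infty$. This point must be a branch point, because $X\to f$ in $C^1$ and $f$ is an immersion elsewhere. By symmetry we may take it to be $p$.

Apply (\ref{blowup}), along a further subsequence, with
$$\rho=\max\{|w(q)|,|w(q')|,\epsilon\}.$$
Since $E_e$ is injective, $w(q)/\rho$ and $w(q')/\rho$ have the same limit $w_\infty$. By the choice of $\rho$, either $|w_\infty|=1$ or $e>0$. So $E_e$ is an immersion at $w_\infty$. By $C^1$ convergence, the rescaled maps are eventually injective on a fixed neighbourhood of $w_\infty$, a contradiction.

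Finally, points $q$ where $dX$ is not injective can accumulate only at branch points. There they are excluded by (\ref{blowup}) with $\rho=\max\{|w(q)|,\epsilon\}$.
\end{proof}

We can now finish the proof of Theorem \ref{t-genus}. By elliptic regularity for (\ref{s1})--(\ref{s2}), the maps $X$ are smooth up to the boundary. They are conformal embeddings that solve (\ref{s1}) with $\mu=0$, so $X(\Sigma)$ satisfies (\ref{laplace}). The closed curve $X(\partial\Sigma)$ is embedded and contained in $\Gamma_\lambda$, so it equals $\Gamma_\lambda$. Thus $X(\Sigma)$ is an invariant drop of genus $k-1$ bounded by a circle, and it lies within distance $O(\epsilon)$ of $S$. \hfill$q.e.d$

\begin{corollary}
For every positive genus, a round circle of $\R^3$ bounds infinitely many non-congruent compact embedded surfaces of that genus with non-zero constant mean curvature.
\end{corollary}

\begin{proof}
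Take $a=0$ and $b=2$ in Theorem \ref{t-genus}, and move each surface by a similarity so that its boundary is the given circle. The ratios of these similarities converge. The surfaces therefore lie in arbitrarily thin neighbourhoods of spheres of bounded radius, although none of them is contained in a sphere. Hence they fall into infinitely many congruence classes.
\end{proof}

An axisymmetric drop bounded by one circle is a disc. Theorems \ref{t-cylinder}--\ref{t-genus} therefore give the statement announced in the introduction.

\begin{theorem}
Let $a,b\in\R$. All drops with $2H=ar^2+b$ that are bounded by a circle are axisymmetric if and only if $27a+2b^3=0$. If $27a+2b^3>0$, all such drops contained in the solid cylinder $r\leq\rho$ are axisymmetric if and only if $\rho\leq c$, where $c$ is the first positive root of $r(ar^2+2b)=4$.
\end{theorem}

Our arguments leave the following questions open, already for cmc-surfaces.
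\begin{enumerate}
\item For which values of $|H|R$ does a circle of radius $R$ bound an embedded surface of positive genus and constant mean curvature $H$?
\item Is an embedded cmc-surface bounded by a circle a spherical cap if it misses the open planar disc bounded by that circle?
\item Can a cmc-surface of positive genus bounded by a circle be stable? See \cite{mn} for this problem.
\end{enumerate}

\end{document}
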